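\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\J}{\mathcal J}
\newcommand{\db}{\bar\partial}

\title{Global regularity on $\C$-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every bounded $\C$-convex domain with smooth boundary the $\db$-Neumann operators and the Bergman projections are continuous in all $L^2$-Sobolev norms, and that the Diederich--Forn\ae ss index equals one. Both facts come from defining functions whose sublevel sets are strongly linearly convex. A defining function plurisubharmonic on the boundary always exists in dimension two, but in higher dimensions it may fail to exist even locally.
\end{abstract}

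\maketitle

This paper solves the problem of global regularity of the $\db$-Neumann operator for $\C$-convex domains. Regularity holds on smooth bounded convex domains (see \cite{BS1}) and fails on some smooth bounded pseudoconvex ones (see \cite{Bar} and \cite{Chr}). For the intermediate class of $\C$-convex domains the question has, as far as we know, remained open. We answer it in the affirmative, with no assumption on the type or on the rank of the Levi form. We also show that the criterion which settles the convex case does not cover this class.

A domain $D\subset\C^n$ is called \textit{$\C$-convex} if all its non-empty intersections with complex lines are connected and simply connected. Throughout, $n\geq2$ and smooth means $C^\infty$. We write $z\cdot w=\sum z_jw_j$ and $\langle z,w\rangle=z\cdot\bar w$. For a function $f$ and $X,Y\in\C^n$ we put $f'=(\partial f/\partial z_1,\dots,\partial f/\partial z_n)$, we denote by $d_Yf$ the real directional derivative, and we set
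$$
\db_Yf=\sum_{k}\frac{\partial f}{\partial\bar z_k}\bar Y_k=\frac{d_Yf+id_{iY}f}2,\qquad
\LL f(X,Y)=\sum_{j,k}\frac{\partial^2f}{\partial z_j\partial\bar z_k}X_j\bar Y_k .
$$
Thus $d_Y^2f+d_{iY}^2f=4\LL f(Y,Y)$.

For a bounded domain $D$ with a smooth defining function $\rho$ the following three conditions are equivalent (see \cite{APS}, \cite{Hor} and \cite{Kis}): $D$ is $\C$-convex; no complex tangent hyperplane of $\partial D$ meets $D$; $d_Y^2\rho(z)\geq0$ whenever $z\in\partial D$ and $\rho'(z)\cdot Y=0$. If the last inequality is strict for $Y\neq0$, then $D$ is \textit{strongly linearly convex}. A defining function $r$ is \textit{plurisubharmonic on the boundary} if $\LL r(Y,Y)\geq0$ on $\partial D$ for all $Y\in\C^n$. The \textit{Diederich--Forn\ae ss index} of $D$ is the supremum of those $\eta\in(0,1)$ for which some smooth defining function $r$ makes $-(-r)^\eta$ strictly plurisubharmonic on $D$ (see \cite{DF1}).

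Pflug and Zwonek \cite{PZ} described the symmetrized bidisc by an inequality $r<0$, with $r$ so chosen that adding a small positive constant to it gives a strongly linearly convex domain. We show that a smooth $\C$-convex domain has many defining functions of this kind, and that for some of them the mixed part of the complex Hessian is arbitrarily small.

\begin{theorem}\label{main}
Let $D\subset\C^n$ be a bounded $\C$-convex domain with smooth boundary. There is a constant $C>0$ such that for every $\epsilon\in(0,1)$ one can find a smooth defining function $r$ of $D$, a neighborhood $U$ of $\partial D$ and a smooth map $X:U\to\C^n$ with the following properties:

{\rm(a)} $C^{-1}\leq|r'|\leq C$ and $r'\cdot X=1$ on $U$;

{\rm(b)} $|\LL r(X,Y)|\leq C\epsilon|Y|$ at every $z\in U$, whenever $r'(z)\cdot Y=0$;

{\rm(c)} $d_Y^2r\geq C^{-1}\epsilon|r||Y|^2$ at every $z\in U\cap D$, whenever $r'(z)\cdot Y=0$.

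In particular, the domains $\{r+t<0\}$ are strongly linearly convex for small $t>0$.
\end{theorem}

The constant $C$ does not depend on $\epsilon$, and this leads to the announced solution.

\begin{corollary}\label{cor}
Let $D\subset\C^n$ be a bounded $\C$-convex domain with smooth boundary. Then the $\db$-Neumann operators $N_q$, $1\leq q\leq n$, and the Bergman projections $P_q$, $0\leq q\leq n$, are continuous on the Sobolev spaces $W^s_{(0,q)}(D)$ for all $s\geq0$. Moreover, the Diederich--Forn\ae ss index of $D$ equals one.
\end{corollary}

For a convex domain both conclusions follow from the existence of a defining function plurisubharmonic on the boundary (see \cite{BS1} and \cite{FH}). The next result says in which dimensions $\C$-convexity provides such a function.

\begin{theorem}\label{psh}
{\rm(a)} Every bounded $\C$-convex domain in $\C^2$ with smooth boundary has a smooth defining function plurisubharmonic on the boundary.

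{\rm(b)} For every $n\geq3$ there is a bounded $\C$-convex domain $\Omega\subset\C^n$ with real analytic boundary and $0\in\partial\Omega$ such that no smooth local defining function near $0$ is plurisubharmonic on the boundary.
\end{theorem}

\noindent{\bf Remark.} Regularity was known for pseudoconvex domains of finite type (see \cite{Cat}) and for $\C$-convex domains with no analytic discs in the boundary. In fact, Zimmer \cite{Zim} proved that on a smooth bounded $\C$-convex domain $N_1$ is compact exactly when there are no such discs. Other criteria restrict the structure of the set of points of infinite type (see \cite{BS2}, \cite{BS3} and, for the index, \cite{Har}). Corollary \ref{cor} needs none of these assumptions.

\noindent{\bf Remark.} The existence of some strongly linearly convex exhaustion is not new. It is due to Jacquet \cite{Jac} for $C^2$ boundaries, and the smoothness was lowered in \cite{Edi} and \cite{Gup}. What Theorem \ref{main} adds is (b), with the uniform bounds in (a) and (c). The Sobolev estimates then follow from the vector field theorem of Boas and Straube. The corrections of the vector field in Step 4 and in the proof of Corollary \ref{cor} also belong to their method (see \cite{BS1}, \cite{BS2} and \cite{SS}).

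\noindent{\bf Remark.} By Corollary \ref{cor} and \cite{BC}, \cite{DF2}, a proper holomorphic map from $D$ onto a smooth bounded pseudoconvex domain in $\C^n$ extends smoothly to $\overline D$.

\noindent{\bf Remark.} No holomorphic change of coordinates near $0$ makes the domain $\Omega$ of Theorem \ref{psh} convex, since a convex local defining function would pull back to a plurisubharmonic one. This is a local counterpart of the examples in \cite{PZ}, which are not biholomorphic to convex domains but are locally convexifiable. Pseudoconvex domains with no local plurisubharmonic defining function were found in \cite{For}, \cite{Beh} and \cite{GH}. Like those authors, we obtain the contradiction from the mixed entry of the complex Hessian.

\medskip

We now fix the notation for the proofs. Assume that $0\in D$ and put $M=\partial D$. Let $\rho$ be a defining function of $D$ which is smooth on $\C^n$ and positive outside $\overline D$. No complex tangent hyperplane passes through $0$, so $a(z):=\rho'(z)\cdot z$ has no zeros near $M$. There we put $G:=\rho'/a$. Then $G(z)\cdot z=1$, and the complex tangent hyperplane at $p\in M$ is
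$$
H_p=\{z\in\C^n:G(p)\cdot z=1\}.
$$
We have $\rho\geq0$ on $H_p$. Let $S$ be the unit sphere of $\C^n$, and consider the compact sets
\begin{align*}
\Sigma&=\{(z,Y)\in M\times S:\rho'(z)\cdot Y=0\},\\
\Sigma_0&=\{(z,Y)\in\Sigma:d_Y^2\rho(z)=0\},\\
\Sigma_1&=\{(z,Y)\in\Sigma_0:(z,iY)\in\Sigma_0\}.
\end{align*}
The set $\Sigma_1$ consists of the unit null vectors of the Levi form.

We look for $r$ in the form $r=\rho/u$ with $u>0$. Let $R(z)=z$ be the radial field. The function $r'\cdot R-a/u$ vanishes on $M$, so
\begin{equation}\label{mixed}
\LL r(R,Y)=\db_Y(r'\cdot R)=\db_Y(a/u)\quad\text{on }\Sigma.
\end{equation}
Thus $u/a$ should nearly satisfy the Cauchy--Riemann equation along the null vectors of the Levi form.

\begin{proof}[Proof of Theorem \ref{main}]
The letters $C,c$ denote positive constants which depend only on $\rho$.

\smallskip
\textit{Step 1. The derivative of $G$.} Let $(z,Y)\in\Sigma$ and $\rho'(z)\cdot V=0$. Differentiating $G\cdot z=1$ and $\rho'=aG$ we get
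\begin{equation}\label{dG}
d_YG\cdot z=0,\qquad 2\Re(a\,d_YG\cdot V)=d_Yd_V\rho .
\end{equation}
The real Hessian of $\rho$ is positive semidefinite on the complex tangent space. So for $(z,Y)\in\Sigma_0$ we have $d_Yd_V\rho=0$ for all such $V$. These vectors form a complex hyperplane not containing $z$, whence
\begin{equation}\label{ker}
d_YG=0\quad\text{on }\Sigma_0.
\end{equation}

\smallskip
\textit{Step 2. Moving a tangent hyperplane.} The field $T=i\overline{\rho'}/|\rho'|^2$ satisfies $\rho'\cdot T=i$, so it is tangent to $M$ in the real sense. For $p\in M$ define a linear form $\ell_p$ and a function $v_p$ on $\C^n$ by
$$
\ell_p(z)=i\,(d_{T(p)}G)(p)\cdot z,\qquad v_p=a\ell_p .
$$
Differentiation of $G\cdot z=1$ in the direction $T$ gives $v_p(p)=1$. We claim that if $w\in M$ and $G(w)=G(p)$, then
\begin{equation}\label{real}
\Im v_p(w)=0,\qquad d_Y\Im v_p(w)=0\ \text{ whenever }(w,Y)\in\Sigma_0 .
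\end{equation}

Take a smooth curve $p(t)$ in $M$ with $p(0)=p$ and velocity $T(p)$ at $t=0$. Uniformly for $z\in H_p$ near $w$ we have $G(p(t))\cdot z=1-it\ell_p(z)+O(t^2)$. The point
$$
\frac z{G(p(t))\cdot z}=z+it\ell_p(z)z+O(t^2)
$$
lies on $H_{p(t)}$, where $\rho\geq0$. Hence, for small $t$ of either sign,
$$
0\leq\rho(z)-2t\Im v_p(z)+O(t^2).
$$
Since $H_p=H_w$, we may take $z=w$, which gives the first part of \eqref{real}. If $(w,Y)\in\Sigma_0$, we take $z=w+sY$ with $s$ real. The function $s\mapsto\rho(w+sY)$ is non-negative and vanishes at $0$ together with two derivatives, so it is $O(s^4)$. The choice $t=\pm s^2$ gives $\Im v_p(w+sY)=O(s^2)$, and \eqref{real} is proved.

If $(w,Y)\in\Sigma_1$, then \eqref{real} applies to both $Y$ and $iY$. Therefore, still assuming that $G(w)=G(p)$,
\begin{equation}\label{CR}
\db_Y\Big(\frac{\Re v_p}a\Big)(w)=\db_Y\ell_p(w)=0 .
\end{equation}

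\smallskip
\textit{Step 3. The choice of $u$.} Fix $\delta>0$ such that $\Re v_p(w)>1/2$ for all $p,w\in M$ with $|p-w|<\delta$. For $\xi\in G(M)$ let $F_\xi=\{w\in M:G(w)=\xi\}$. Choose a maximal system $p_1,\dots,p_m\in F_\xi$ with mutual distances at least $\delta$, and put
$$
u_\xi=\Big(\sum_{j=1}^m(\Re v_{p_j})^2\Big)^{1/2}.
$$
By maximality $u_\xi>1/2$ on $F_\xi$. The number $m$ is bounded in terms of $n$, $\delta$ and the diameter of $M$, so $u_\xi\leq C$ on $M$. Since $(u_\xi/a)^2=\sum(\Re v_{p_j}/a)^2$, formula \eqref{CR} shows that $\db_Y(u_\xi/a)(w)=0$ for $(w,Y)\in\Sigma_1$, $w\in F_\xi$.

Now fix $\epsilon\in(0,1)$. By the compactness of $M$ and $\Sigma_1$, each $\xi\in G(M)$ has an open neighborhood $W_\xi\subset\C^n$ such that at all points $z\in M$ with $G(z)\in W_\xi$ we have
$$
u_\xi>1/2,\qquad|\db_Y(u_\xi/a)|<\epsilon\ \text{ whenever }(z,Y)\in\Sigma_1.
$$
Cover $G(M)$ by finitely many sets $W_{\xi_k}$, and take non-negative $\chi_k\in C_0^\infty(W_{\xi_k})$ with $\sum\chi_k=1$ on $G(M)$. Define
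\begin{equation}\label{u}
u=\sum_k(\chi_k\circ G)\,u_{\xi_k}+\epsilon|aR| .
\end{equation}
This function is smooth near $M$, and $1/2\leq u\leq C$ on $M$. By \eqref{ker} we have $\db_Y(\chi_k\circ G)=0$ on $\Sigma_1$, so the partition of unity causes no error:
\begin{equation}\label{small}
|\db_Y(u/a)|\leq C\epsilon\quad\text{on }\Sigma_1 .
\end{equation}
We extend $u$ from a neighborhood of $M$ to a positive smooth function on $\C^n$ and put $r=\rho/u$. The bounds on $|r'|$ in (a) hold near $M$.

\smallskip
\textit{Step 4. The field $X$.} Let $p\in M$. The form $\LL r$ is positive semidefinite on the complex tangent space at $p$. Split that space orthogonally as $E_0\oplus E_1$, where $E_0$ is the kernel of the form. By \eqref{mixed} and \eqref{small}, the vector $X^0=u(p)p/a(p)$ satisfies $r'(p)\cdot X^0=1$ and $|\LL r(X^0,Y)|\leq C\epsilon|Y|$ for $Y\in E_0$. The form is definite on $E_1$, so there is $V\in E_1$ with $\LL r(X^0+V,Y)=0$ for all $Y\in E_1$. Also $\LL r(V,Y)=0$ for $Y\in E_0$. Hence $X_p=X^0+V$ satisfies (b) at $p$.

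By continuity, the field $X_p/(r'\cdot X_p)$ satisfies (b) near $p$ with the constant doubled. Both (b) and the equation $r'\cdot X=1$ are pointwise convex conditions on $X$. A partition of unity therefore gives $X$ near $M$, and (a) and (b) are proved.

\smallskip
\textit{Step 5. The level sets.} The submanifold $\Sigma$ of $\C^n\times S$ is the common zero set of the functions $\rho$, $d_Y\rho$, $d_{iY}\rho$, whose differentials are independent along $\Sigma$. Composing $d_Y^2\rho|_\Sigma$ with a smooth retraction onto $\Sigma$, we get a smooth function $\Theta\geq0$ near $\Sigma$ such that $d_Y^2\rho-\Theta$ vanishes on $\Sigma$. Thus there are smooth real functions $A,B_1,B_2$ of $(z,Y)$, defined near $\Sigma$ and depending only on $\rho$, such that the operators
$$
\J_0f=d_Y^2f-B_1d_Yf-B_2d_{iY}f,\qquad \J f=\J_0f-Af
$$
satisfy $\J\rho=\Theta$. Clearly,
\begin{equation}\label{J}
\J f=d_Y^2f\quad\text{wherever}\quad f=d_Yf=d_{iY}f=0 .
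\end{equation}
We shall prove that $\J u\geq c\epsilon$ on $\Sigma_0$.

First we show that for every complex linear form $\ell$ and every component $G_j$ of $G$,
\begin{equation}\label{proj}
\J(a\ell)=\J(G_ja\ell)=0\quad\text{on }\Sigma_0 .
\end{equation}
For small real $t$ let $\Phi_t(z)$ be either $z/(1-t\ell(z))$ or $z+t\ell(z)e_j$, where $e_j$ is the $j$-th coordinate vector. Put $\rho_t=\rho\circ\Phi_t$. The derivative $\dot\rho$ of $\rho_t$ at $t=0$ equals $2\Re(a\ell)$ or $2\Re(G_ja\ell)$, respectively. Given $(w,Y)\in\Sigma_0$, let $w_t=\Phi_t^{-1}(w)$ and let $Y_t\in S$ be a positive multiple of $\Phi_t'(w_t)^{-1}Y$. The map $\Phi_t$ takes complex lines to complex lines, so
$$
\Phi_t(w_t+\lambda Y_t)=w+\mu_t(\lambda)Y
$$
with $\mu_t$ holomorphic, $\mu_t(0)=0$ and $\mu_t'(0)>0$. The function $\lambda\mapsto\rho(w+\lambda Y)$ vanishes at $0$ together with its gradient and its second derivative along the real axis. The same then holds for $\lambda\mapsto\rho_t(w_t+\lambda Y_t)$, and so $(\J\rho_t)(w_t,Y_t)=0$. Differentiating at $t=0$ we obtain
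$$
(\J\dot\rho)(w,Y)+\frac d{dt}\Big|_{t=0}\Theta(w_t,Y_t)=0 .
$$
The second term vanishes because $\Theta$ has a minimum at $(w,Y)$. Applying this to $\ell$ and to $i\ell$ we get \eqref{proj}.

Wherever $d_Yg=0$ we have $\J(gf)=g\J f+f\J_0g$. At $(w,Y)\in\Sigma_0$ take $g=G_j$ and $f=a\ell$ with $\ell(w)\neq0$. Then \eqref{ker} and \eqref{proj} give $\J_0G_j=0$. The operator $\J_0$ is real, so the chain rule and \eqref{ker} give $\J_0(\chi_k\circ G)=0$ on $\Sigma_0$. Consequently, for every smooth $f$,
\begin{equation}\label{comm}
\J\big((\chi_k\circ G)f\big)=(\chi_k\circ G)\J f\quad\text{on }\Sigma_0 .
\end{equation}

Next let $f$ be a smooth map into $\mathbb R^N$. At a point where $f\neq0$ and $\J f=0$ we have
$$
\J|f|=\frac{|f|^2|d_Yf|^2-(f\cdot d_Yf)^2}{|f|^3}\geq0,
$$
with equality only if $d_Yf$ is a multiple of $f$. By \eqref{proj} it follows that $\J u_\xi\geq0$ on $\Sigma_0$ wherever $u_\xi>0$. The same formula applies to $f=aR$. Here $d_Yf=(d_Ya)z+aY$ is not a multiple of $z$, because $\rho'\cdot Y=0\neq\rho'\cdot z$. So $\J|aR|\geq c$ on the compact set $\Sigma_0$. Now \eqref{u} and \eqref{comm} give $\J u\geq c\epsilon$ on $\Sigma_0$.

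Finally, let $z\in D$ be close to $M$, let $t=-r(z)$, and let $Y\in S$ satisfy $r'(z)\cdot Y=0$. Then $(z,Y)$ is close to $\Sigma$. Applying \eqref{J} to the function $u(r+t)=\rho+tu$, with $t$ held constant, we get
$$
u\,d_Y^2r=\Theta+t\J u\quad\text{at }(z,Y).
$$
On an open neighborhood $O$ of $\Sigma_0$ we have $\J u\geq c\epsilon/2$ and $\Theta\geq0$. Near the compact set $\Sigma\setminus O$ the function $\Theta$ has a positive lower bound and $\J u$ is bounded. In both cases the right-hand side is at least $c\epsilon t/2$ once $t$ is small enough. After shrinking $U$ this is (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the following theorem of Boas and Straube (see \cite{BS2} and \cite{BS3}; the hypotheses are needed there only near the points of infinite type). Let $D$ be a bounded pseudoconvex domain with a smooth defining function $\rho$. Suppose that there is $C>0$ such that for every $\epsilon>0$ some smooth vector field $Z=\sum Z_k\partial/\partial z_k$ satisfies
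$$
C^{-1}<|Z\rho|<C,\qquad|\arg Z\rho|<\epsilon,\qquad
\big|\partial\rho\big([Z,\partial/\partial\bar z_j]\big)\big|<\epsilon
$$
near $\partial D$ for $j=1,\dots,n$. Then $N_q$, $1\leq q\leq n$, and $P_q$, $0\leq q\leq n$, are continuous on $W^s_{(0,q)}(D)$ for all $s\geq0$. In our notation $Z\rho=\rho'\cdot Z$, and the last expression is $|\rho'\cdot\partial Z/\partial\bar z_j|$.

Take $r$ and $X$ from Theorem \ref{main}, and put
$$
b=\LL r(X,\overline{r'})/|r'|^2,\qquad Z=(1+br)X .
$$
Applying $\db_Y$ to the identity $r'\cdot Z=1+br$ we get
$$
r'\cdot\db_YZ=b\,\db_Yr-\LL r(X,Y)\quad\text{on }M,\quad Y\in\C^n .
$$
The right-hand side vanishes for $Y=\overline{r'}$. On the orthogonal complement of this vector its modulus is at most $C\epsilon|Y|$, by (b). So the same bound holds for all $Y$. On $M$ we have $\rho'=ur'$, where $u=|\rho'|/|r'|$ lies between two positive constants independent of $\epsilon$. Thus $\rho'\cdot Z=u$ and $|\rho'\cdot\partial Z/\partial\bar z_j|\leq Cu\epsilon$ on $M$. As $\epsilon$ is arbitrary, the quoted theorem applies.

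Now fix $\eta\in(0,1)$. With $C$ from Theorem \ref{main}, choose $\epsilon$ so that $4C^3\epsilon<1-\eta$, and let $\varphi=-(-r)^\eta$. At a point of $U\cap D$ put $t=-r$ and write a given vector as $V=Y+\mu X$, where $r'\cdot Y=0$. By (c) we have $\LL r(Y,Y)\geq\epsilon t|Y|^2/(2C)$. Together with (b) this gives
\begin{multline*}
\frac{\LL\varphi(V,V)}{\eta t^{\eta-1}}=\LL r(V,V)+\frac{1-\eta}t|\mu|^2\\
\geq\frac{\epsilon t}{4C}|Y|^2+\Big(\frac{1-\eta-4C^3\epsilon}t+\LL r(X,X)\Big)|\mu|^2 .
\end{multline*}
So $\varphi$ is strictly plurisubharmonic on $\{\varphi>-4c\}$ for some $c>0$. Let $\psi$ be a regularized maximum of $\varphi$ and $\delta|z|^2-2c$, with $\delta>0$ and the regularization parameter small. Then $\psi$ is smooth, negative and strictly plurisubharmonic on $D$, and $\psi=\varphi$ near $M$. The function $-(-\psi)^{1/\eta}$, continued by $r$, is the required defining function.
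\end{proof}

\begin{proof}[Proof of Theorem \ref{psh}]
(a) We keep the notation introduced above. Let
$$
Y=(-\partial\rho/\partial z_2,\partial\rho/\partial z_1)/|\rho'|,\qquad\lambda=\LL\rho(Y,Y)\geq0\quad\text{on }M.
$$
We treat $Y$, $iY$ and $T$ as real vector fields, which form a frame on $M$. Let $V$ stand for $Y$ or $iY$. On the complex tangent line the real Hessian of $\rho$ is positive semidefinite with trace $4\lambda$. So \eqref{dG} gives $|VG|\leq C\lambda$.

A smooth function $g\geq0$ on a closed manifold satisfies $|\nabla g|=O(\sqrt g)$. Applying this to $C\lambda\pm f$, where $f$ is a real component of $VG$, we get $T(VG)=O(\sqrt\lambda)$. The bracket $[V,T]$ equals $bT$ plus a combination of $Y$ and $iY$, with $b$ real. Hence
$$
V(TG)=b\,TG+O(\sqrt\lambda).
$$
By Step 2 we have $iTG\cdot z=1/a$, so $TG\neq0$. It follows that the unit vector $m=iTG/|TG|$ satisfies $Vm=O(\sqrt\lambda)$.

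Let $u$ be a positive smooth extension of $1/|TG|$, and put $r=\rho/u$. On $M$ we have $u/a=m\cdot z$, so $\db_Y(u/a)=(\db_Ym)\cdot z=O(\sqrt\lambda)$. By \eqref{mixed},
$$
|\LL r(R,Y)|^2\leq C\LL r(Y,Y)\quad\text{on }M .
$$
In the basis $Y,R$ the complex Hessian of $r+Kr^2$ on $M$ differs from that of $r$ only in the $(R,R)$ entry, which grows by $2K|a/u|^2$. It is therefore positive semidefinite for large $K$. It remains to extend $r+Kr^2$ from a neighborhood of $M$ to a defining function of $D$.

\smallskip
(b) For $z\in\C^2$ put
$$
P(z)=|z|^6+6|z|^2|z_1z_2|^2+4\Re\big((z_1\bar z_2)^3\big),\qquad Q(z)=|z_1|^4-|z_2|^4 ,
$$
and let $\Gamma$ be the compact group $\{g\in\C^2:|g_1|=|g_2|=1,\ g_1^3=g_2^3\}$. We first prove that
\begin{equation}\label{P}
P(z)\geq|z|^6,\qquad d_v^2P(z)\geq|z|^2|\langle v,z\rangle|^2,\qquad z,v\in\C^2,
\end{equation}
and that
\begin{equation}\label{flat}
\LL P(Y,Y)=0\quad\text{at }tg,\qquad g\in\Gamma,\ t>0,\ Y=(g_1,-g_2).
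\end{equation}

Since $P(\lambda z)=|\lambda|^6P(z)$, we may assume that $z=(r_1e^{i\theta},r_2)$ with $r_j\geq0$ and $r_1^2+r_2^2=1$. Put
$$
e=(-r_2e^{i\theta},r_1),\quad\sigma=2r_1r_2,\quad\tau=r_1^2-r_2^2,\quad\gamma+i\beta=\sigma e^{3i\theta}.
$$
Then $z,e$ is an orthonormal basis and $\beta^2+\gamma^2+\tau^2=1$. At the point $z+\mu e$, where $\mu=x-iy$, the functions $|z|^2$ and $2z_1\bar z_2$ take the values
$$
1+|\mu|^2\qquad\text{and}\qquad e^{i\theta}\big(\sigma(1-|\mu|^2)+2(\tau x+iy)\big).
$$
Hence $P(z+\mu e)=p_0+p_1(\mu)+p_2(\mu)+O(|\mu|^3)$, where
\begin{align*}
p_0&=1+\tfrac12\sigma^2(3+\gamma),\\
p_1(\mu)&=3\sigma\big((2+\gamma)\tau x-\beta y\big),\\
\tfrac13p_2(\mu)&=\big(\tau^2+\tfrac12\sigma^2(1-\gamma)\big)(x^2+y^2)\\
&\qquad+2(1+\gamma)\tau^2x^2-4\beta\tau xy+2(1-\gamma)y^2 .
\end{align*}
In particular $1+\sigma^2\leq p_0\leq3$, which gives the first part of \eqref{P}. If $\sqrt2z\in\Gamma$, then $\gamma=1$ and $\beta=\tau=0$, so $p_2\equiv0$. This proves \eqref{flat}.

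For the second part of \eqref{P} we may assume, by continuity, that $\gamma>-1$. With $k=(1+\gamma)\tau x-\beta y$, the last line of the formula for $p_2$ equals $2(k^2+\tau^2y^2)/(1+\gamma)$. Since $1+\gamma\leq2$ and $1-\gamma\geq\beta^2/(1+\gamma)$, we get $p_2\geq3(A_1+A_2)$, where
$$
A_1=\tau^2x^2+\frac{2k^2}{1+\gamma},\qquad A_2=2\tau^2y^2+\frac{\sigma^2\beta^2x^2}{2(1+\gamma)} .
$$
We have $p_1(\mu)=3\sigma(\tau x+k)$ and $p_1(i\mu)=3\sigma((2+\gamma)\tau y+\beta x)$. The Cauchy--Schwarz inequality gives
\begin{align*}
p_1(\mu)^2&\leq9(p_0-1)A_1\leq6p_0A_1,\\
p_1(i\mu)^2&\leq9\big(\tfrac12\sigma^2(2+\gamma)^2+2(1+\gamma)\big)A_2\leq30p_0A_2 .
\end{align*}
In the last step we used $(2+\gamma)^2\leq\frac94(3+\gamma)$ and $2(1+\gamma)\leq3+\sigma^2\leq2+p_0$, which bound the bracket by $\frac{13}4p_0$. Thus
\begin{equation}\label{p2}
p_2(\mu)\geq\frac{p_1(\mu)^2}{2p_0}+\frac{p_1(i\mu)^2}{10p_0}.
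\end{equation}
Let $v=\lambda z+\mu e$, where $\lambda=\lambda_1+i\lambda_2=\langle v,z\rangle$. Expanding $P(z+sv)=|1+s\lambda|^6P\big(z+\frac{s\mu}{1+s\lambda}e\big)$ in $s$ we find
$$
\tfrac12d_v^2P(z)=15p_0\lambda_1^2+3p_0\lambda_2^2+5\lambda_1p_1(\mu)-\lambda_2p_1(i\mu)+p_2(\mu).
$$
By \eqref{p2} and completion of squares this is at least $\frac52p_0\lambda_1^2+\frac12p_0\lambda_2^2$, and \eqref{P} follows.

Now use the coordinates $(z,w,\zeta)\in\C^2\times\C\times\C^{n-3}$, and for $\kappa\in[0,1]$ put
$$
\rho_\kappa=\Re w+|w|^2(9+|z|^2)+P(z)+|z|^{10}+|\zeta|^2+\kappa Q(z)\Im w .
$$
We show that $\Omega=\{\rho_\kappa<0\}$ has the required properties if $\kappa>0$ is small. The constants $C$ below do not depend on $\kappa$.

Since $|Q\Im w|\leq\frac12(|z|^6+|z|^2|w|^2)$, we have
\begin{equation}\label{low}
\rho_\kappa\geq\Re w+9|w|^2+\tfrac12|z|^6+|\zeta|^2 .
\end{equation}
So $\{\rho_\kappa\leq0\}$ lies in the interior of $B=\{|z|,|w|,|\zeta|\leq1\}$, and on $\{\rho_\kappa\leq0\}$ we have $|z|^6\leq2|w|$ and $|\zeta|^2\leq|w|$. For $V=(v,\omega,\xi)$ we have on $B$
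$$
\tfrac12d_V^2\big(|w|^2(9+|z|^2)\big)\geq9|\omega|^2-4|w||\omega||v|+|w|^2|v|^2\geq|\omega|^2+\tfrac12|w|^2|v|^2 .
$$
Together with \eqref{P} this yields
$$
d_V^2\rho_0\geq\Lambda:=|z|^2|\langle v,z\rangle|^2+(|z|^8+|w|^2)|v|^2+|\omega|^2+|\xi|^2\quad\text{on }B .
$$
Thus $\rho_0$ is convex on $B$. It takes negative values, so $0$ is a regular value of it. Hence, for small $\kappa$, the set $\Omega$ is a bounded domain with real analytic boundary, and $0\in\partial\Omega$.

Put $b_j=v_j\bar z_j$. Then
$$
d_v^2Q=4(|b_1|^2-|b_2|^2)+8\big((\Re b_1)^2-(\Re b_2)^2\big).
$$
As $b_1+b_2=\langle v,z\rangle$ and $|b_1-b_2|\leq|z||v|$, we get $|d_v^2Q|\leq12|z||v||\langle v,z\rangle|$. Therefore
$$
|d_V^2(Q\Im w)|\leq6\Lambda+8|z|^3|v||\omega| .
$$
Let $V$ be a complex tangent vector at a point of $\partial\Omega$. If $|w|\geq1/40$, then clearly $|z|^3|v||\omega|\leq C\Lambda$. If $|w|<1/40$, then $\Re(\partial\rho_\kappa/\partial w)\geq1/4$, and the tangency gives
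$$
|\omega|\leq C|z|(|z|^4+|w|)|v|+C|\zeta||\xi| .
$$
Since $|z|^3|\zeta|\leq\sqrt2|w|$, we again obtain $|z|^3|v||\omega|\leq C\Lambda$. So $d_V^2\rho_\kappa\geq(1-C\kappa)\Lambda$, and $\Omega$ is $\C$-convex for small $\kappa$. We fix such a $\kappa>0$ and write $\rho=\rho_\kappa$.

Suppose that $e^h\rho$ is plurisubharmonic on the boundary near $0$, where $h$ is real and smooth. Fix $g\in\Gamma$ and put $Y=(g_1,-g_2)$. For small $t>0$ there is a boundary point $(tg,w_t,0)$ with $w_t$ real and $w_t=O(t^6)$. At that point there is a complex tangent vector $V=(Y,\omega_t,0)$ with $\omega_t=O(t^5)$. Let $E$ be the coordinate vector of the variable $w$. From \eqref{flat}, from $Q'(tg)\cdot Y=4t^3$ and from
$$
\partial\rho/\partial\bar w=\tfrac12+w(9+|z|^2)+\tfrac i2\kappa Q
$$
we obtain, at that point,
\begin{align*}
e^{-h}\LL(e^h\rho)(V,V)&=\LL\rho(V,V)=O(t^8),\\
e^{-h}\LL(e^h\rho)(V,E)&=\LL\rho(V,E)+(h'\cdot V)\,\partial\rho/\partial\bar w\\
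&=2i\kappa t^3+\frac12\Big(g_1\frac{\partial h}{\partial z_1}-g_2\frac{\partial h}{\partial z_2}\Big)(tg,0,0)+O(t^4).
\end{align*}
By the Cauchy--Schwarz inequality the second quantity is $O(t^4)$. Let $\sum c_{IJ}z^I\bar z^J$ be the Taylor series of $h(z,0,0)$, where $I=(I_1,I_2)$ and $J$ are multi-indices. Comparing the coefficients of $t^3$ we get
$$
\sum_{|I|+|J|=4}(I_1-I_2)\,c_{IJ}\,g^{I-J}=-4i\kappa,\qquad g\in\Gamma .
$$
We average this identity over $\Gamma$. The character $g^{I-J}$ is trivial only if $I-J$ is an integer multiple of $(3,-3)$, and for $|I|+|J|=4$ this forces $I=J$. The numbers $c_{II}$ are real, so the average of the left-hand side is real. This contradicts $\kappa>0$.
\end{proof}

\noindent{\bf Remark.} By \eqref{low}, the function $\Re w$ attains its minimum on $\overline\Omega$ only at $(0,-1/9,0)$, and the real Hessian of $\rho$ is positive definite there. Replace $\rho$ by a regularized maximum of $\rho$ and $\delta-1/9-\Re w$, with $\delta>0$ small and a still smaller regularization parameter. We get a smooth bounded $\C$-convex domain which coincides with $\Omega$ near $0$ and has a piece of a real hyperplane in its boundary. For this domain $N_1$ is not compact and no defining function is plurisubharmonic on the boundary, while Corollary \ref{cor} applies.

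\noindent{\bf Remark.} Our method does not decide the following two questions.

(a) Does a smooth bounded $\C$-convex domain carry a plurisubharmonic function comparable to $-\operatorname{dist}(\cdot,\partial D)$? By Theorem \ref{psh} it cannot in general be smooth up to the boundary.

(b) Does the statement on the Diederich--Forn\ae ss index remain true for $C^2$ boundaries and $C^2$ defining functions?

\begin{thebibliography}{99}

\bibitem{APS} M.~Andersson, M.~Passare, R.~Sigurdsson, \textit{Complex convexity and analytic functionals}, Birkh\"auser, Basel, 2004.

\bibitem{Bar} D.~E.~Barrett, \textit{Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. 168 (1992), 1--10.

\bibitem{Beh} M.~Behrens, \textit{Plurisubharmonic defining functions of weakly pseudoconvex domains in $\C^2$}, Math. Ann. 270 (1985), 285--296.

\bibitem{BC} S.~Bell, D.~Catlin, \textit{Boundary regularity of proper holomorphic mappings}, Duke Math. J. 49 (1982), 385--396.

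\bibitem{BS1} H.~P.~Boas, E.~J.~Straube, \textit{Sobolev estimates for the $\db$-Neumann operator on domains in $\C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991), 81--88.

\bibitem{BS2} H.~P.~Boas, E.~J.~Straube, \textit{De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\db$-Neumann problem}, J. Geom. Anal. 3 (1993), 225--235.

\bibitem{BS3} H.~P.~Boas, E.~J.~Straube, \textit{Global regularity of the $\db$-Neumann problem: a survey of the $L^2$-Sobolev theory}, in: Several Complex Variables, MSRI Publ. 37, Cambridge Univ. Press, 1999, 79--111.

\bibitem{Cat} D.~Catlin, \textit{Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987), 131--191.

\bibitem{Chr} M.~Christ, \textit{Global $C^\infty$ irregularity of the $\db$-Neumann problem for worm domains}, J. Amer. Math. Soc. 9 (1996), 1171--1185.

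\bibitem{DF1} K.~Diederich, J.~E.~Forn\ae ss, \textit{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. 39 (1977), 129--141.

\bibitem{DF2} K.~Diederich, J.~E.~Forn\ae ss, \textit{Boundary regularity of proper holomorphic mappings}, Invent. Math. 67 (1982), 363--384.

\bibitem{Edi} A.~Edigarian, \textit{Strongly linearly convex exhaustion of $\C$-convex domains with $C^{1,\alpha}$ boundary}, arXiv:2607.26696.

\bibitem{For} J.~E.~Forn\ae ss, \textit{Plurisubharmonic defining functions}, Pacific J. Math. 80 (1979), 381--388.

\bibitem{FH} J.~E.~Forn\ae ss, A.-K.~Herbig, \textit{A note on plurisubharmonic defining functions in $\C^n$}, Math. Ann. 342 (2008), 749--772.

\bibitem{GH} A.-K.~Gallagher, T.~Harz, \textit{On plurisubharmonic defining functions for pseudoconvex domains in $\C^2$}, arXiv:2204.13270.

\bibitem{Gup} N.~Gupta, \textit{Strongly linearly convex exhaustion of a class of $\C$-convex domains}, arXiv:2609.35474.

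\bibitem{Har} P.~S.~Harrington, \textit{The Diederich--Forn\ae ss index and good vector fields}, arXiv:1705.05815.

\bibitem{Hor} L.~H\"ormander, \textit{Notions of convexity}, Birkh\"auser, Boston, 1994.

\bibitem{Jac} D.~Jacquet, \textit{$\C$-convex domains with $C^2$ boundary}, Complex Var. Elliptic Equ. 51 (2006), 303--312.

\bibitem{Kis} C.~O.~Kiselman, \textit{A differential inequality characterizing weak lineal convexity}, Math. Ann. 311 (1998), 1--10.

\bibitem{PZ} P.~Pflug, W.~Zwonek, \textit{Exhausting domains of the symmetrized bidisc}, Ark. Mat. 50 (2012), 397--402.

\bibitem{SS} E.~J.~Straube, M.~K.~Sucheston, \textit{Plurisubharmonic defining functions, good vector fields, and exactness of a certain one form}, Monatsh. Math. 136 (2002), 249--258.

\bibitem{Zim} A.~Zimmer, \textit{Compactness of the $\db$-Neumann problem on domains with bounded intrinsic geometry}, J. Funct. Anal. 281 (2021), 108992.

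\end{thebibliography}

\end{document}
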